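\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\X}{\mathcal{X}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\jy}{\langle y\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Classification of blow-up for supercritical gKdV]{Classification of blow-up and strong instability of solitons for slightly $L^2$-supercritical gKdV equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $\partial_tu+(u_{xx}+|u|^{p-1}u)_x=0$ for $p>5$ close to $5$. We consider all $H^1$ data whose scale invariant mass is less than $1+\delta^*$ times that of the ground state, where $\delta^*>0$ does not depend on $p$. We prove that the solution either is global and bounded in $H^1$, or blows up in finite time and converges, after rescaling, to the exact self-similar profile found by Koch. The second case is stable. It occurs for all nonzero data of nonpositive energy in this class, and for all multiples $aQ_p$ of the ground state with $1<a<1+\delta^*$. Thus, for these $p$, the solitons are unstable by self-similar blow-up, as numerical simulations have long suggested.
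\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}
This paper concerns the Cauchy problem
\begin{equation}\label{CP}
\partial_tu+(u_{xx}+f(u))_x=0,\qquad u(0)=u_0\in H^1(\R),\qquad f(u)=|u|^{p-1}u,
\end{equation}
with $p>5$. By \cite{KPV,St} it is locally well-posed in $H^1$, and if the maximal time $T$ is finite then $\|u_x(t)\|_{L^2}\to\infty$ as $t\to T$. The mass and the energy
\[
M(u)=\int u^2,\qquad E(u)=\int\Big(\frac12u_x^2-F(u)\Big),\qquad F(u)=\frac{|u|^{p+1}}{p+1},
\]
are conserved. Put
\[
\alpha=\frac2{p-1},\qquad\sigma=\frac12-\alpha>0.
\]
The scaling $u\mapsto\lambda^\alpha u(\lambda^3t,\lambda x)$ preserves the equation and the two quantities
\[
\mu(u)=\|u\|_{L^2}^{1-\sigma}\|u_x\|_{L^2}^{\sigma},\qquad \mathcal M(u)=E(u)M(u)^{\frac{1-\sigma}{\sigma}}.
\]
We call $\mu$ the scale invariant mass. The ground state $Q_p$ is the positive even $H^1$ solution of $Q_p''-Q_p+Q_p^p=0$, and $Q_p(x-t)$ is the soliton. Its energy is
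\begin{equation}\label{EQ}
E(Q_p)=\frac{\sigma}{2(1-\sigma)}M(Q_p)>0.
\end{equation}
If $\mathcal M(u_0)<\mathcal M(Q_p)$ and $\mu(u_0)<\mu(Q_p)$, the sharp Gagliardo--Nirenberg inequality shows that the solution is global and bounded \cite{We,FLP}.

\subsection{On the supercritical problem}
For $p=5$, blow-up near the ground state has been analyzed in depth, see \cite{MM1,Me,MM2,MMR1}. In the energy space it is far from universal. There is a continuum of blow-up rates, and there are solutions which blow up in infinite time \cite{MMR3,MP}.

For $p>5$ the solitons are orbitally unstable \cite{BSS}. The flow in a small neighborhood of them is described in \cite{Co,JLZ}, but these works do not follow the solutions which leave that neighborhood. The computations of Bona, Dougalis, Karakashian and McKinney \cite{BDKM}, Dix and McKinney \cite{DM}, and Klein and Peter \cite{KP} lead to the following conjecture: \emph{a soliton with slightly increased amplitude blows up in finite time, and the singularity is asymptotically self-similar}. A formal normal form for this transition near $p=5$ is derived in \cite{Ch}. A basic difficulty is that \eqref{CP} has no analogue of Glassey's virial argument.

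Blow-up has been established for $p$ close to $5$. Koch \cite{K} constructed a profile $U_p\in\dot H^1\cap L^{p+1}$, which is not in $L^2$, such that
\[
(T-t)^{-\alpha/3}\,U_p\big((T-t)^{-1/3}x\big)
\]
solves the equation. Lan \cite{L1} proved that data within $H^1$ distance of order $(p-5)^{15}$ from a truncation of this profile blow up at the self-similar rate. His solutions stay close to the profile, but convergence is not obtained. In \cite{L2} he constructed solutions with several such singularities, and pointed out that the existence of other blow-up rates is an open problem. Some properties of general solutions away from the soliton region are proved in \cite{FM}. To our knowledge, for no $p>5$ was it known that data arbitrarily close to the soliton can blow up, or that the sign of the energy forces blow-up near the ground state.

\subsection{Statement of the main theorems}
Let $\X=\dot H^{1/4}\cap\dot H^1$, realized as a subspace of $L^4$. It embeds in $L^r$ for $4\le r\le\infty$, and it contains $H^1$ as a dense subspace. The profile $U_p$, defined in \eqref{Up}, belongs to $\X$.

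\begin{theorem}[Classification of blow-up]\label{T1}
There exist $p^*>5$ and $\delta^*>0$ such that the following holds for all $p\in(5,p^*)$. Let $u_0$ belong to
\[
\mathcal A_p=\{u_0\in H^1:\ \mu(u_0)<(1+\delta^*)\mu(Q_p)\}.
\]
Then the solution of \eqref{CP} satisfies exactly one of the following.

\emph{(Bounded)} $T=+\infty$, and $\|u_x(t)\|_{L^2}\le K_p\|u_0'\|_{L^2}$ for all $t\ge0$, where $K_p=\exp(2\sigma^{-3/4})$.

\emph{(Blow-up)} $T<+\infty$, and there are $x^*\in\R$ and $\iota\in\{-1,1\}$ such that, as $t\to T$,
\begin{equation}\label{conv}
\big\|(T-t)^{\alpha/3}\,u\big(t,x^*+(T-t)^{1/3}\,\cdot\,\big)-\iota U_p\big\|_{\X}=O\big((T-t)^{1/30}\big).
\end{equation}
The set of $u_0\in\mathcal A_p$ leading to \emph{(Blow-up)} is open in $H^1$.
\end{theorem}

Negative times are covered by the symmetry $u(t,x)\mapsto u(-t,-x)$.

\begin{theorem}[Blow-up criterion and strong instability]\label{T2}
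Let $p\in(5,p^*)$, and let $u_0\in\mathcal A_p$ satisfy $\mu(u_0)>\mu(Q_p)$.
\begin{enumerate}
\item If $\mathcal M(u_0)<\mathcal M(Q_p)$, then \emph{(Blow-up)} occurs in both time directions.
\item If $\mathcal M(u_0)=\mathcal M(Q_p)$, then \emph{(Blow-up)} occurs in at least one time direction. In a direction where it does not, $u(t)$ converges in $H^1$ to $\pm Q_p$, modulo scaling and translation.
\end{enumerate}
Part (1) applies to every nonzero $u_0\in\mathcal A_p$ with $E(u_0)\le0$, and to $u_0=aQ_p$ for every $a\in(1,1+\delta^*)$.
\end{theorem}

One step of the proof needs no restriction on the mass.

\begin{theorem}[Asymptotic stability of the profile]\label{T3}
For $p\in(5,p^*)$ there is $\varrho(p)>0$ such that every $u_0\in H^1$ with $\|u_0-U_p\|_{\X}<\varrho(p)$ leads to \emph{(Blow-up)}, with $\iota=1$.
\end{theorem}

\noindent{\it Comments on the theorems.}

{\it 1. Blow-up speed.} By \eqref{conv}, $(T-t)^{(1-\sigma)/3}\|u_x(t)\|_{L^2}\to\|U_p'\|_{L^2}$. So in $\mathcal A_p$ there is a single rate and a single profile up to sign, and there is no blow-up in infinite time. In this class the question raised in \cite{L2} has a negative answer. No decay of the data is assumed. The exotic regimes of the critical equation thus disappear when $p$ crosses $5$.

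{\it 2. Size of the class.} Since $\delta^*$ is independent of $p$, the set $\mathcal A_p$ is the supercritical counterpart of the class $\|u_0\|_{L^2}<\|Q_5\|_{L^2}+\alpha^*$ of \cite{Me,MM2}. The radiation may be much larger than $p-5$, which is the size of the mechanism driving the collapse. In $\mathcal A_p\cap\{\mathcal M<\mathcal M(Q_p)\}$, blow-up occurs if and only if $\mu(u_0)>\mu(Q_p)$.

{\it 3. The Schr\"odinger equation.} For slightly supercritical NLS, the analogue of \cite{L1} is \cite{MRS}, and the stability of the exact profile is studied in \cite{Li} by spectral methods. Here we do not study the spectrum of the operator linearized at $U_p$.

{\it 4. What remains open.} The constants $p^*$ and $\delta^*$ are not explicit. We prove nothing for $p$ far from $5$, nor for general data of negative energy outside $\mathcal A_p$.

\subsection{Outline of the proof}
If a solution concentrates at scale $\lambda$, its rescaled mass is $\lambda^{-2\sigma}M(u_0)$. This quantity is eventually large, but it barely changes as long as $|\log\lambda|\ll1/\sigma$. We show that a much shorter range, of length $(\log\sigma)^2$ in $\log\lambda$, is enough to bring the solution into the basin of attraction of $U_p$.

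\subsubsection{Modulation estimates (Sections 2 and 3)}
In an exponentially weighted space, as in Pego and Weinstein \cite{PW}, the linearized critical flow decays modulo a space of dimension three. We derive this from the virial inequality of Martel and Merle \cite{MM1}, with a mixed energy--virial functional modeled on \cite{MMR1}. Up to radiation arriving from the right, the collapse rate $\beta=-\lambda_s/\lambda$ then follows the logistic law $\beta_s\approx2\beta(\beta_V-\beta)$, where $\beta_V\sim\sigma$ is the rate of Koch's solution.

\subsubsection{Monotonicity tools (Section 4)}
We use Kato's identities \cite{Ka} in the manner of \cite{MM1}. The mass identity gives a bound on $\int\beta^2ds$ which is uniform in $p$. The energy identity controls the radiation on the right. The latter idea comes from \cite{L1}. We apply it to the energy relative to the \emph{exact} profile, so that no source term remains.

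\subsubsection{End of the proof (Sections 5--7)}
These homogeneous estimates give Theorem \ref{T3}. For a general collapsing solution, the pigeonhole principle provides a window of scales on which $\beta$ is uniformly small. In that window, the radiation on the right, the local error and the global error become in turn smaller than any power of $\sigma$. From then on the mass is no longer needed.

\subsection{Notations}
We write $(\cdot,\cdot)$ for the $L^2$ pairing, $\|\cdot\|_r$ for the $L^r$ norm, and $\jy=(1+y^2)^{1/2}$. We set
\[
Q=Q_5,\qquad \Lambda=\alpha+y\partial_y,\qquad\Lambda_0=\tfrac12+y\partial_y,\qquad L=-\partial_y^2+1-5Q^4,
\]
\[
\|h\|_{\loc}^2=\int h^2\sech(y/20),\qquad\|h\|_{H^j_\kappa}=\|e^{\kappa y}h\|_{H^j},\qquad L^2_\kappa=H^0_\kappa.
\]
The constants are fixed in this order: $\kappa\le10^{-6}$ small, $R_0$ large, $\delta_0$ small, $\delta^*$ small, and finally $p^*-5$ small. Implicit constants do not depend on $p$, $\delta_0$ or the solution. They may depend on $\kappa$ after Proposition \ref{lin}, and on $R_0$ after Proposition \ref{int}. We also put
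\begin{equation}\label{eps}
R_*=(\log\sigma)^2,\qquad\e=e^{-R_*/100}.
\end{equation}
Any fixed positive power of $\e$ is smaller than any fixed power of $\sigma$ for $p$ close to $5$. Moreover $e^{\kappa R_*}\le\e^{-1/10000}$.

\section{Self-similar profile and the linearized flow}

\subsection{Self-similar profile}
The following result is due to Koch. The bounds are a weakened form of \cite[Propositions 12 and 15]{K}, as recorded in \cite[Proposition 2.1]{L1} and \cite[Proposition 2.1]{L2}.

\begin{proposition}[Koch \cite{K}]\label{Koch}
For $p>5$ close to $5$ there are $b\sim\sigma$ and a smooth positive solution $V_K$ of $b\Lambda V_K+(V_K''-V_K+f(V_K))'=0$ such that $|V_K-Q_p|\lesssim b(1+b|y|)^{-\alpha}$ and, for $0\le k\le3$,
\[
|V_K^{(k)}(y)|\lesssim e^{-|y|/10}+(1+b|y|)^{-\alpha-k}\times\begin{cases}b^{1+k}&\text{if }y\le0,\\ e^{-1/(4b)}&\text{if }y\ge0.\end{cases}
\]
\end{proposition}

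The profile in \eqref{conv} is
\begin{equation}\label{Up}
U_p(z)=(3b)^{-\alpha/3}V_K\big(b^{-1}+(3b)^{-1/3}z\big).
\end{equation}

Fix $\Gamma_1,\Gamma_2\in C_0^\infty(-1,1)$ with $(\Gamma_1,Q')=(\Gamma_2,\Lambda_0Q)=1$ and $(\Gamma_1,\Lambda_0Q)=(\Gamma_2,Q')=0$. If $\|w-Q_p\|_\infty$ is small, the implicit function theorem gives a unique $(l,y_0)$ near $(1,0)$ such that
\begin{equation}\label{IFT}
l^\alpha w(l\,\cdot+y_0)-Q_p\perp\Gamma_1,\Gamma_2,\qquad|l-1|+|y_0|\lesssim\|w-Q_p\|_\infty.
\end{equation}
Let $V=l^\alpha V_K(l\,\cdot+y_0)$ be obtained in this way from $V_K$.

Throughout the paper, $W$ stands for either $Q_p$ or $V$. It solves
\[
(W''+f(W))'=\gamma_WW'-\beta_W\Lambda W,
\]
where $(\beta_{Q_p},\gamma_{Q_p})=(0,1)$, $\beta_V=l^3b\sim\sigma$ and $\gamma_V=l^2(1-by_0)=1+O(\sigma)$. Let $\tau(y)=\sigma(1+\sigma|y|)^{-\alpha}$. For $0\le k\le3$ we have
\begin{gather}
|W-Q_p|\lesssim\tau,\qquad|W^{(k)}|\lesssim e^{-|y|/11}+\frac{\sigma^k\tau}{(1+\sigma|y|)^{k}}\lesssim\jy^{-\alpha-k},\label{W1}\\
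|W^{(k)}|\lesssim e^{-y/11}+e^{-c/\sigma}\jy^{-\alpha-k}\quad\text{for }y\ge0.\label{W2}
\end{gather}
Since $\alpha>1/3$, a dyadic partition of unity and \eqref{W1} give
\begin{equation}\label{W3}
\|W\|_\X+\|W'\|_\X+\|\Lambda W\|_\X\lesssim1.
\end{equation}

\subsection{The linearized critical flow}
Recall that $LQ'=0$ and $L\Lambda_0Q=-2Q$. We use two known coercivity properties. There is $\mu_0>0$ such that, for all $z\in H^1$,
\begin{align}
(Lz,z)&\ge\mu_0\|z\|_{H^1}^2-\mu_0^{-1}S(z),\label{co1}\\
\int\big(3z_y^2+z^2-5Q^4z^2+20yQ'Q^3z^2\big)&\ge\mu_0\|z\|_{H^1}^2-\mu_0^{-1}S(z),\label{co2}
\end{align}
where $S(z)=(z,Q)^2+(z,\Lambda_0Q)^2+(z,y\Lambda_0Q)^2$. For \eqref{co1} see \cite[Lemma 2.1]{MMR1}. Inequality \eqref{co2} is due to Martel and Merle \cite{MM1}; see \cite[(3.16)]{CM} for this formulation.

By \cite[Proposition 2.2]{MMR1} there is a smooth function $P_0$ with
\[
(LP_0)'=\Lambda_0Q,\quad P_0(+\infty)=0,\quad P_0(-\infty)=\tfrac12\textstyle\int Q,\quad(P_0,Q)=\frac1{16}(\int Q)^2,
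\]
whose derivatives are all $O(e^{-|y|/2})$. We add a combination of $Q'$ and $\Lambda_0Q$ to get a function $P\perp\Gamma_1,\Gamma_2$. For some constant $c_P$,
\[
(LP)'=\Lambda_0Q-c_PQ',\qquad P(-\infty)^2=4(P,Q)>0.
\]
Pair the identity $20Q^3Q'P=LP'-(LP)'$ with $P$, and use $(LP',P)=-P(-\infty)^2-((LP)',P)$. This gives the flux identity (compare \cite{MMR1,K})
\begin{equation}\label{flux}
10(Q^3Q'P,P)+c_P(P',Q)-(\Lambda_0P,Q)=-2(P,Q).
\end{equation}
The space $\mathcal K=\operatorname{span}\{Q',\Lambda_0Q,P\}\subset L^2_\kappa$ is invariant under $\mathcal L=\partial_yL$. We write $\dist(\cdot,\mathcal K)$ for the distance to $\mathcal K$ in $L^2_\kappa$.

\begin{proposition}\label{lin}
If $\kappa>0$ is small enough, there are $c_0,C>0$ such that, for $t>0$,
\[
\dist(e^{t\mathcal L}g,\mathcal K)\le Ce^{-2c_0t}\min\big\{\dist(g,\mathcal K),\ t^{-1/2}\|g\|_{H^{-1}_\kappa}\big\}.
\]
\end{proposition}

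\begin{proof}
After conjugation by $e^{\kappa y}$, the symbol of $\partial_y-\partial_y^3$ has real part $-\kappa+\kappa^3-3\kappa\xi^2$. The operator $\partial_y(5Q^4\,\cdot)$ is of order one. By Duhamel's formula, $e^{t\mathcal L}$ is therefore a semigroup on each $H^j_\kappa$, and for $t\le1$ it maps $H^j_\kappa$ to $H^{j+1}_\kappa$ with norm $O_{\kappa,j}(t^{-1/2})$. As $\mathcal K$ is invariant, it suffices to prove exponential decay in $H^1_\kappa$ modulo $\mathcal K$ for smooth solutions.

The matrix of pairings of $(Q',\Lambda_0Q,P)$ with $(y\Lambda_0Q,\Lambda_0Q,Q)$ is triangular and invertible. Let $z(t)$ be the projection of $e^{t\mathcal L}g$ onto $\{S=0\}$ along $\mathcal K$. Since $(\mathcal Lz,Q)=0$, we have
\[
z_t=(Lz)_y+c_1Q'+c_2\Lambda_0Q,\qquad c_1^2+c_2^2\lesssim I:=\int(z_y^2+z^2)e^{-|y|/2}.
\]
Let $\psi=e^{2\kappa y}$ and $\varphi=B\tanh(y/B)$, with $B$ large and $\kappa\le B^{-2}$. The constants below are independent of $B$ and $\kappa$. Put
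\[
\mathcal N=\int(z_y^2+z^2)\psi,\qquad\mathcal H=\int(z_y^2+z^2-5Q^4z^2)\psi,\qquad\mathcal V=\int z^2\varphi\psi.
\]

We have $\mathcal H_t=2\int(\psi Lz-\psi'z_y)z_t$. The terms with $c_1,c_2$ contribute $O(\kappa I)$, because $LQ'=0$ and $(z,L\Lambda_0Q)=0$. Hence
\[
\mathcal H_t=-\int\big((Lz)^2+2z_{yy}^2+2z_y^2\big)\psi'+\int z_y^2\psi'''+O(\kappa I)\le-\frac\kappa2\mathcal N+C\kappa I,
\]
where we used $z=Lz+z_{yy}+5Q^4z$.

Next, with $\Psi=\varphi\psi$,
\[
\mathcal V_t=-\int(3z_y^2+z^2-5Q^4z^2)\Psi'-20\int Q^3Q'z^2\Psi+\int z^2\Psi'''+2(c_1Q'+c_2\Lambda_0Q,z\Psi).
\]
The weight satisfies
\begin{gather*}
|\Psi'-\varphi'\psi|\lesssim\kappa B\psi,\qquad|\Psi'''|\lesssim B^{-2}\varphi'\psi+\kappa B\psi,\\
|\Psi-y\varphi'\psi|+|\Psi-y|\lesssim B^{-2}e^{|y|/10}.
\end{gather*}
Also $(Q',yz)=(\Lambda_0Q,yz)=0$. The function $\tilde z=z\sqrt{\varphi'\psi}$ satisfies $I\lesssim\|\tilde z\|_{H^1}^2$ and $S(\tilde z)\lesssim B^{-2}\|\tilde z\|_2^2$. Therefore $-\mathcal V_t$ equals the left side of \eqref{co2} evaluated at $\tilde z$, up to $O(B^{-1}\|\tilde z\|_{H^1}^2+\kappa B\mathcal N)$. Fixing $B$ large, we get
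\[
\mathcal V_t\le-cI+C\kappa B\mathcal N.
\]
For $\kappa$ small, $\mathcal F=\mathcal H+\kappa^{1/2}\mathcal V$ thus satisfies $\mathcal F_t\le-\frac\kappa4\mathcal N$. Applying \eqref{co1} to $e^{\kappa y}z$ gives $\mathcal F\sim\mathcal N$. So $\mathcal N$ decays exponentially.
\end{proof}

\section{Geometrical decomposition and modulation estimates}

\subsection{Geometrical decomposition}
Given $C^1$ parameters $\lambda(t)>0$ and $x(t)$, write
\[
u(t,x)=\lambda^{-\alpha}w\Big(s,\frac{x-x(t)}\lambda\Big),\qquad\frac{ds}{dt}=\frac1{\lambda^3},\qquad\beta=-\frac{\lambda_s}\lambda,\qquad\gamma=\frac{x_s}\lambda.
\]
Then
\begin{gather}
w_s+(w_{yy}+f(w))_y=\gamma w_y-\beta\Lambda w,\label{weq}\\
M(w)=\lambda^{-2\sigma}M(u_0),\qquad E(w)=\lambda^{2-2\sigma}E(u_0).\label{cons}
\end{gather}
We say that $w$ is \emph{normalized} on an interval if, on that interval,
\[
w-Q_p\perp\Gamma_1,\Gamma_2,\qquad\|w-Q_p\|_\infty\le\delta_0,\qquad\|w\|_\X\lesssim1.
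\]
By \eqref{IFT}, \eqref{W3} and the usual modulation argument (see \cite[Lemma 2.5]{MMR1}), such parameters exist as long as $u(t)$ is close, modulo scaling and translation, to $Q_p$ in $H^1$ or to $V$ in $\X$. The distance from $w$ to $Q_p$, respectively $V$, is then at most a constant times the given one.

In Sections 3 and 4, $w$ is normalized and comes from an $H^1$ solution. In Section 3 we also allow the stationary solution $w\equiv V$ of \eqref{weq}. As usual, the local mass and energy identities are derived for $H^3$ solutions, in the variables $(t,x)$ where no unbounded weight occurs. The resulting inequalities extend in integrated form to $H^1$ solutions by continuous dependence.

For $W\in\{Q_p,V\}$ set $h=w-W$, $\tilde\beta=\beta-\beta_W$, $\tilde\gamma=\gamma-\gamma_W$, and
\begin{gather*}
G=f(W+h)-f(W),\qquad N=G-f'(W)h,\\
\tilde F=F(W+h)-F(W)-f(W)h,\qquad g=\tilde\gamma W'-\tilde\beta\Lambda W.
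\end{gather*}
Then $\|h\|_\infty\lesssim\delta_0$, and
\begin{gather}
h_s+(h_{yy}+G)_y=\gamma h_y-\beta\Lambda h+g,\label{heq}\\
|Gh|+|\tilde F|\lesssim W^{p-1}h^2+|h|^{p+1},\quad|N|\lesssim W^{p-2}h^2+|h|^p,\quad|G-5Q^4h|\lesssim\delta_0|h|.\label{pt}
\end{gather}

Let $\chi$ be smooth, with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. For $R\in\{R_0,R_*\}$ put $\chi_R=\chi(\cdot-R)$ and $\bar h=\chi_Rh$. With $m=(P,Q_p)\sim1$, define
\begin{gather*}
\ell=\|h\|_\loc,\qquad a=m^{-1}(h,Q_p),\qquad\theta=\|h-aP\|_\loc+\delta_0\ell,\\
n=\dist(\bar h,\mathcal K),\qquad\eta^2=e^{2\kappa R}\int_R^\infty(h_y^2+h^2)e^{-\frac{y-R}{100}}dy,\qquad D=|a|+n+\eta.
\end{gather*}
Here $a$ is the slow mode, $n$ is the damped part, and $\eta$ measures the radiation on the right. We have
\begin{equation}\label{cmp}
|a|+\theta\lesssim\ell\lesssim\delta_0,\qquad\ell+\|\bar h\|_{L^2_\kappa}\lesssim D,\qquad\theta\lesssim n+\eta+\delta_0D.
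\end{equation}
Indeed, $\|h-\bar h\|_\loc\lesssim\eta$ and $\|\cdot\|_\loc\lesssim\|\cdot\|_{L^2_\kappa}$. The pairings with $\Gamma_1,\Gamma_2,Q_p$ are bounded on $L^2_\kappa$ and are coordinates on $\mathcal K$. On $\bar h-aP$ they take the values $0$, $0$, $O(\eta)$. Hence $\|\bar h-aP\|_{L^2_\kappa}\lesssim n+\eta$, and \eqref{cmp} follows.

\subsection{Modulation estimates}

\begin{lemma}\label{mod}
We have
\begin{equation}\label{mod1}
|\tilde\beta-a|+|\tilde\gamma-c_Pa|\lesssim\theta,\qquad|\tilde\beta|+|\tilde\gamma|\lesssim\ell.
\end{equation}
Moreover, for $s\ge s_1$,
\begin{equation}\label{duh}
n(s)\lesssim e^{-2c_0(s-s_1)}n(s_1)+\int_{s_1}^s\frac{e^{-2c_0(s-s')}}{\sqrt{s-s'}}\,\Phi(s')\,ds',
\end{equation}
where
\[
\Phi=(\delta_0+e^{-R/20})D+(1+R|\beta|)\eta+|\beta|\,\|\jy\bar h\|_{L^2_\kappa}.
\]
If $R=R_*$ and $|\beta|\le\sigma^{1/10}$, then
\begin{equation}\label{Phi}
\Phi\lesssim\delta_0D+\eta+\e\|h\|_\infty.
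\end{equation}
\end{lemma}

\begin{proof}
Pairing \eqref{heq} with $\Gamma_i$ and using \eqref{pt} gives
\[
(\mathcal Lh+\tilde\gamma Q'-\tilde\beta\Lambda_0Q,\Gamma_i)=O\big(\delta_0(\ell+|\tilde\beta|+|\tilde\gamma|)\big).
\]
Since $(\mathcal Lh,\Gamma_i)=a(\Lambda_0Q-c_PQ',\Gamma_i)+O(\theta)$, we obtain \eqref{mod1}.

Next, $\bar h_s=\mathcal L\bar h+\tilde\gamma Q'-\tilde\beta\Lambda_0Q+g_1+g_2+g_3$, where
\begin{align*}
g_1&=\chi_R\big((\gamma-1)h-G+5Q^4h\big)_y+[\chi_R,\mathcal L]h,\\
g_2&=-\beta\chi_R\Lambda h=-\beta\big((y\bar h)_y+(\alpha-1)\bar h-y\chi_R'h\big),\\
g_3&=\tilde\gamma(\chi_RW'-Q')-\tilde\beta(\chi_R\Lambda W-\Lambda_0Q).
\end{align*}
The commutator is of order two and is supported in $[R,R+1]$. Hence
\[
\|g_1\|_{H^{-1}_\kappa}\lesssim\delta_0D+\eta,\qquad\|g_2\|_{H^{-1}_\kappa}\lesssim|\beta|\big(\|\jy\bar h\|_{L^2_\kappa}+R\eta\big).
\]
By \eqref{W1} and \eqref{W2}, $|W-Q|\lesssim\sigma$ on $\R$ and $|W-Q|\lesssim\sigma^{1/2}e^{-y/22}$ on $[0,R+1]$. So $\|g_3\|_{H^{-1}_\kappa}\lesssim(\sigma^{1/2}+e^{-R/20})\ell$. The terms $\tilde\gamma Q'$ and $\tilde\beta\Lambda_0Q$ lie in $\mathcal K$. Duhamel's formula and Proposition \ref{lin} now give \eqref{duh}.

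For $R=R_*$, splitting at $y=-\sigma^{-1/20}$ gives $\|\jy\bar h\|_{L^2_\kappa}\lesssim\sigma^{-1/20}D+\e\|h\|_\infty$. This proves \eqref{Phi}.
\end{proof}

\begin{lemma}[Law of the slow mode]\label{law}
The profile satisfies
\begin{equation}\label{Vexp}
\|V-Q_p-\beta_VP\|_\loc+|\gamma_V-1-c_P\beta_V|+|\sigma M(Q_p)-2m\beta_V|\lesssim\delta_0\sigma.
\end{equation}
For a normalized solution,
\begin{align}
ma_s&=\sigma M(Q_p)\beta-2ma^2+O(\ell\theta)&&\text{if }W=Q_p,\label{lawQ}\\
a_s&=-2(\beta_V+a)a+O\big((\sigma+\ell)\theta\big)&&\text{if }W=V.\label{lawV}
\end{align}
\end{lemma}

\begin{proof}
First take $w\equiv V$, $W=Q_p$ and $R=R_*$. Then $\ell\lesssim\sigma$, and $\eta\le\sigma^2$ by \eqref{W2}. Letting $s_1\to-\infty$ in \eqref{duh} and using \eqref{Phi}, we get $n\lesssim\delta_0\sigma$, hence $\theta\lesssim\delta_0\sigma$. With \eqref{mod1}, this bounds the first two terms of \eqref{Vexp}.

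Now let $w$ be any normalized solution and $v=w-Q_p$. Pair \eqref{weq} with $Q_p$. Since $Q_p'$ is in the kernel of $-\partial_y^2+1-f'(Q_p)$ and $(\Lambda Q_p,Q_p)=-\sigma M(Q_p)$,
\begin{gather*}
\frac d{ds}(w,Q_p)=\sigma M(Q_p)\beta+\mathcal B(w),\\
\mathcal B(w)=\big(f(w)-f(Q_p)-f'(Q_p)v,Q_p'\big)+(\gamma-1)(v_y,Q_p)-\beta(\Lambda v,Q_p).
\end{gather*}
The same identity holds for the stationary solution $W$. Let $v_W=W-Q_p$, so that $|v_W|\lesssim\beta_W$. By Taylor's formula,
\begin{align*}
\mathcal B(w)-\mathcal B(W)={}&10\big(Q^3Q'(2v_W+h),h\big)+\tilde\gamma(v_y,Q)+(\gamma_W-1)(h_y,Q)\\
&-\tilde\beta(\Lambda_0v,Q)-\beta_W(\Lambda_0h,Q)+O\big(\delta_0(\beta_W+\ell)\ell\big).
\end{align*}
We replace $(h,\tilde\beta,\tilde\gamma)$ by $a(P,1,c_P)$, with error $O(\theta)$. We replace $(v_W,\gamma_W-1)$ by $\beta_W(P,c_P)$, with error $O(\delta_0\beta_W)$. Then \eqref{flux} gives
\[
ma_s=\sigma M(Q_p)\tilde\beta-2m(2\beta_W+a)a+O\big((\beta_W+\ell)\theta\big).
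\]
For $W=Q_p$ this is \eqref{lawQ}. Applied to $w\equiv V$, \eqref{lawQ} reads
\[
0=\sigma M(Q_p)\beta_V-2m\beta_V^2+O(\delta_0\sigma^2),
\]
which completes \eqref{Vexp}. For $W=V$ we deduce $\sigma M(Q_p)\tilde\beta=2m\beta_Va+O(\sigma\theta)$, and \eqref{lawV} follows.
\end{proof}

The next lemma says that $V$ attracts the solution locally in space, up to the radiation on the right.

\begin{lemma}\label{attr}
Let $W=V$ and $R=R_*$, and assume $|\beta|\le\sigma^{1/10}$ on $[s_1,s_2]$. Put
\[
\zeta(s)=e^{-c_0(s-s_1)}n(s_1)+\sup_{s_1\le s'\le s}e^{-c_0(s-s')}\big(\eta(s')+\e\|h(s')\|_\infty\big).
\]
Then $\ell\lesssim|a|+\zeta$ on $[s_1,s_2]$. At almost every time at which $a\ge-\beta_V/2$ and $\zeta\le\sigma^2$,
\begin{equation}\label{adec}
\beta\ge\beta_V/3,\qquad|a|_s\le-\beta|a|+C\zeta.
\end{equation}
\end{lemma}

\begin{proof}
For a function $k$ write $k^*(s)=\sup_{s_1\le s'\le s}e^{-c_0(s-s')}|k(s')|$. By \eqref{duh} and \eqref{Phi}, $n^*+\eta^*\lesssim\zeta+\delta_0D^*$. By \eqref{lawV} and \eqref{cmp}, $|a_s|\lesssim\delta_0D$, so $a^*\le|a|+C\delta_0D^*$. Therefore $D^*\lesssim|a|+\zeta$, and then $\theta\lesssim\delta_0|a|+\zeta$. This gives the bound on $\ell$, as well as
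\[
|\beta-\beta_V-a|\lesssim\delta_0|a|+\zeta,\qquad|a_s+2(\beta_V+a)a|\lesssim\delta_0(\sigma+|a|)|a|+\zeta.
\]
If $a\ge-\beta_V/2$, then $\beta_V+a\gtrsim\sigma+|a|$. If also $\zeta\le\sigma^2$, we get $|\beta-\beta_V-a|\le\frac1{10}(\beta_V+a)$ and $|a|_s\le-\frac32(\beta_V+a)|a|+C\zeta$. This implies \eqref{adec}.
\end{proof}

\section{Monotonicity tools and estimates on the error term}

Let $\Theta(y)=\frac2\pi\arctan e^y$. Then $\Theta'=\frac1\pi\sech$, $|\Theta'''|\le\Theta'$, and $\Theta'\lesssim\Theta\le\min(1,e^y)$.

\subsection{Monotonicity of the mass}
In this subsection $W=Q_p$, and we assume
\begin{equation}\label{tube}
\|w(s)-Q_p\|_{H^1}\le\delta_0\quad\text{for }s\in[s_1,s_2].
\end{equation}

\begin{lemma}\label{mass}
We have $|(\ell^2)_s|\lesssim1$. If $\phi=\Theta((y-y_0)/A)$ with $y_0\ge0$ and $A\ge100$, then
\[
\int_{s_1}^{s_2}\!\!\int(h_y^2+h^2)\phi'\,dy\,ds\lesssim\|h(s_1)\|_2^2+\big(e^{-y_0/A}+\delta_0^2(y_0+A)^2\big)\int_{s_1}^{s_2}\ell^2ds.
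\]
\end{lemma}

\begin{proof}
From \eqref{heq} and $\partial_y\tilde F=Gh_y+NW'$ we get, for any smooth weight $\phi$,
\begin{align*}
\lambda^{-2\sigma}\frac d{ds}\Big(\lambda^{2\sigma}\int h^2\phi\Big)={}&-\int\big(3h_y^2+(\gamma-\beta y)h^2\big)\phi'+\int h^2\phi'''\\
&+2\int(Gh-\tilde F)\phi'+2\int(gh-NQ_p')\phi.
\end{align*}
The choice $\phi=\sech(y/20)$ gives the first claim.

For the second, note that $\phi+\phi'\lesssim e^{-y_0/A}e^{|y|/100}$. By \eqref{pt} and \eqref{mod1}, the last two integrals are $O(\delta_0\int h^2\phi'+e^{-y_0/A}\ell^2)$. Since $|\beta y|\le\frac14+\beta^2y^2$ and $|\beta|\lesssim\ell$,
\[
\int|\beta y|h^2\phi'\le\frac14\int h^2\phi'+C\delta_0^2(y_0+A)^2\ell^2.
\]
Finally, $\lambda^{2\sigma}$ varies by at most a factor $2$, by \eqref{cons} and \eqref{tube}. Integrating in $s$ gives the result.
\end{proof}

\begin{proposition}\label{int}
Under \eqref{tube}, we have
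\[
\int_{s_1}^{s_2}\ell^2ds\lesssim H:=\|h(s_1)\|_2+\|h(s_2)\|_2.
\]
\end{proposition}

\begin{proof}
Take $R=R_0$, and write $[\,\cdot\,]$ for the norm of $L^2(s_1,s_2)$. Lemma \ref{mass} with $y_0=R_0$ and $A=100$ gives
\[
[\eta]\le C(R_0)H+Ce^{\kappa R_0}\big(e^{-R_0/200}+\delta_0R_0\big)[D].
\]
Since $|\beta|\lesssim\ell$, we have $R_0|\beta|\eta+|\beta|\,\|\jy\bar h\|_{L^2_\kappa}\le C(R_0)\delta_0D$. Young's inequality in \eqref{duh} then gives
\[
[n]\le C(R_0)H+\big(Ce^{-R_0/20}+C(R_0)\delta_0\big)[D]+C[\eta].
\]
So for any given $\nu>0$, if $R_0$ is large and then $\delta_0$ is small,
\[
[n]+[\eta]+[\theta]\le C(R_0)H+\nu[D].
\]
By \eqref{cons},
\[
2\sigma\int_{s_1}^{s_2}\beta\,ds=\log\frac{M(w(s_2))}{M(w(s_1))}=O(H).
\]
Integrating \eqref{lawQ} therefore yields $[a]^2\le CH+C[D][\theta]$. Altogether $[D]^2\le C(R_0,\nu)H+C\nu[D]^2$, with $C$ independent of $R_0$. We fix $\nu$ small and use $\ell\lesssim D$.
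\end{proof}

\subsection{Monotonicity of the energy}
Here \eqref{tube} is not assumed. Let $\mathfrak e=\frac12h_y^2-\tilde F$ and $Z=\|h\|_\X\lesssim1$. For a smooth weight $\phi$,
\begin{equation}\label{en}
\begin{split}
\Big(\frac d{ds}+2(1-\sigma)\beta\Big)\int\mathfrak e\phi={}&-\int\Big(\frac12(h_{yy}+G)^2+h_{yy}^2-G_yh_y+(\gamma-\beta y)\mathfrak e\Big)\phi'\\
&+\frac12\int h_y^2\phi'''+\int\big(N(\gamma W'-\beta\Lambda W)+h_yg_y-Gg\big)\phi.
\end{split}
\end{equation}
To check this, insert \eqref{heq} in $\frac d{ds}\int\mathfrak e\phi=-\int\big((h_{yy}+G)\phi+h_y\phi'\big)h_s$. The variations of $\mathfrak e$ in the directions $h_y$ and $\Lambda h$ are, respectively,
\[
\mathfrak e_y+NW'\qquad\text{and}\qquad y\mathfrak e_y+(2+2\alpha)\mathfrak e+N\Lambda W.
\]
The second formula uses Euler's relation $Gh+NW=(p+1)\tilde F$.

From now on
\[
\phi=\Theta\Big(\frac{y-R_*}{100}\Big),\qquad\mathcal R=\int\mathfrak e\phi,\qquad r^2=\int h_y^2\phi.
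\]

\begin{lemma}[Energy on the right]\label{right}
Let $W\in\{Q_p,V\}$ and $|\beta|\le\sigma^{1/10}$. Then
\[
\mathcal R_s+2(1-\sigma)\beta\mathcal R\lesssim\e Z^2+\int|h|^{p+1}\phi',\qquad\Big|\mathcal R-\frac{r^2}2\Big|\lesssim\e Z^2+\int|h|^{p+1}\phi.
\]
\end{lemma}

\begin{proof}
Since $\phi\le\min(1,\e e^{y/100})$, the bounds \eqref{W1} and \eqref{W2} give
\begin{equation}\label{leak}
(\phi+\phi')|W^{(k)}|\lesssim\e\jy^{-\alpha-k}.
\end{equation}
Recall that $\alpha(p-1)=2$ and $\|h\|_4+\|h\|_\infty\lesssim Z$. Hence $\int W^{p-1}h^2\phi\lesssim\e Z^2$, which proves the second estimate. In the same way, \eqref{pt}, \eqref{mod1} and \eqref{leak} show that the last integral in \eqref{en} is $O(\e Z^2)$.

From $|G_y|\lesssim(W+|h|)|h_y|+|W'||h|$ we get
\[
\int|G_yh_y|\phi'\lesssim\delta_0\int h_y^2\phi'+\e Z^2.
\]
Where $|\beta y|\ge\frac14$ we have $|y|\ge\frac14\sigma^{-1/10}$, and so $|y|\phi'\le\e$. Therefore
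\[
-\int(\gamma-\beta y)\mathfrak e\phi'\le-\frac14\int h_y^2\phi'+C\e Z^2+C\int|h|^{p+1}\phi'.
\]
As $|\phi'''|\le10^{-4}\phi'$, the first estimate follows from \eqref{en}.
\end{proof}

To control $h$ on the whole line we use
\[
\mathcal E=\int\mathfrak e,\qquad X=\|\omega\hat h\|_2,\qquad\omega(\xi)=\frac{|\xi|^{1/4}}{1+\xi^2}.
\]
Note that $Z\sim X+\|h_y\|_2$.

\begin{lemma}[Global estimates]\label{glob}
Let $W=V$. Assume that $\ell\le\sigma^2$ and that $\int|h|^{p+1}\le\delta_0\|h_y\|_2^2+\rho^2$ for some function $\rho(s)\ge0$. Then
\begin{gather}
\mathcal E_s+\beta\mathcal E\lesssim\ell^2+\rho^2,\qquad\|h_y\|_2^2\le4\mathcal E+C(\ell^2+\rho^2),\label{g1}\\
X_s+\tfrac15\beta X\lesssim\ell+\|h_y\|_2+\rho.\label{g2}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{mod1}, $\beta=\beta_V+O(\sigma^2)\sim\sigma$. We use Hardy's inequality $\|h/\jy\|_2\lesssim\ell+\|h_y\|_2$. Since $\tau^{p-1}\le\sigma^2\jy^{-2}$,
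\[
\Pi:=\int\big(\tau^{p-1}h^2+|h|^{p+1}\big)\lesssim\ell^2+\delta_0\|h_y\|_2^2+\rho^2.
\]
Also $\int|\tilde F|\lesssim\ell^2+\Pi$. This gives the second part of \eqref{g1}.

By \eqref{W1} and \eqref{mod1},
\begin{gather*}
|\gamma V'-\beta\Lambda V|\lesssim e^{-|y|/12}+\sigma\tau,\qquad|g|\lesssim\ell(e^{-|y|/12}+\tau),\\
|g_{yy}|\lesssim\ell\big(e^{-|y|/12}+\sigma^3(1+\sigma|y|)^{-2-\alpha}\big).
\end{gather*}
We have $\int\tau|h|^p\le\Pi$, and $\int\tau^p|h|\lesssim\sigma^{5/2}\Pi^{1/2}$ by the Cauchy--Schwarz inequality. Hence
\[
\int|N(\gamma V'-\beta\Lambda V)|+\int|Gg|\lesssim\ell^2+\sigma\Pi,\qquad\int|hg_{yy}|\lesssim\ell^2+\sigma^{3/2}\ell\|h_y\|_2.
\]
Identity \eqref{en} with the weight $1$ becomes
\[
\mathcal E_s+2(1-\sigma)\beta\mathcal E\lesssim\ell^2+\rho^2+\delta_0\sigma\|h_y\|_2^2.
\]
By the second part of \eqref{g1}, the last term is absorbed by $(1-2\sigma)\beta\mathcal E$, up to $O(\ell^2+\rho^2)$. This proves \eqref{g1}.

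The Fourier transform of $\Lambda h$ is $(\alpha-1-\xi\partial_\xi)\hat h$. So \eqref{heq} gives
\[
\frac12(X^2)_s\le-\beta\int\Big(\frac14-\sigma-\frac{2\xi^2}{1+\xi^2}\Big)\omega^2|\hat h|^2d\xi+CX\big(\|G\|_2+\|g\|_{\dot H^{1/4}}\big).
\]
The term containing $2\xi^2/(1+\xi^2)$ is $O(X\|h_y\|_2)$. By \eqref{W3}, $\|g\|_{\dot H^{1/4}}\lesssim\ell$. Finally,
\[
\|G\|_2\lesssim\|h/\jy\|_2+\Big(\int|h|^{p+1}\Big)^{1/2}\lesssim\ell+\|h_y\|_2+\rho.
\]
This proves \eqref{g2}.
\end{proof}

\section{Asymptotic stability of the self-similar profile}

\begin{proposition}\label{stab}
Let $u$ be an $H^1$ solution. Assume that at some time it is normalized, with $\|w-V\|_\X\le\e^{1/200}$. Then \emph{(Blow-up)} holds with $\iota=1$.
\end{proposition}

Since $U_p$ is a rescaled translate of $V$, Theorem \ref{T3} follows from this proposition, \eqref{IFT} and \eqref{W3}.

\begin{proof}
Let the given time be $s=0$. Take $W=V$ and $R=R_*$, and put $Z_0=Z(0)$.

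{\bf Step 1.} \emph{Closing the bootstrap.} For a function $k$ on $[0,s_2]$ write
\[
\langle\!\langle k\rangle\!\rangle=\sup_{0\le s\le s_2}e^{\beta_Vs/10}|k(s)|,\qquad Y=\langle\!\langle Z\rangle\!\rangle.
\]
Assume that $Y\le\e^{1/400}$. We show that $Y\le\e^{1/250}$.

We have $|a|+\ell+\zeta\lesssim e^{\kappa R_*}Y\ll\sigma^2$ and $\beta=\beta_V+O(\sigma^2)$. Moreover $\int|h|^{p+1}\lesssim Z^6$. So Lemmas \ref{attr}, \ref{right} and \ref{glob} apply, the last with $\rho=CZ^3$. The quantities $|a|$ and $X$ are damped at a rate at least $\beta_V/6$, and the quadratic quantities $\mathcal E$ and $\mathcal R$ at a rate at least $\beta_V/3$. Each integration in time therefore costs a factor $O(\sigma^{-1})$ in the weighted norms.

From \eqref{g1} and \eqref{g2} we get $Y\lesssim\sigma^{-2}(Z_0+\langle\!\langle\ell\rangle\!\rangle+Y^3)$. The cubic term can be absorbed, so
\begin{equation}\label{b1}
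Y\lesssim\sigma^{-2}\big(Z_0+\langle\!\langle\ell\rangle\!\rangle\big).
\end{equation}
Lemma \ref{attr} and the bound $n(0)\lesssim e^{\kappa R_*}Z_0$ give
\begin{equation}\label{b2}
\langle\!\langle\ell\rangle\!\rangle\lesssim\sigma^{-1}\big(e^{\kappa R_*}Z_0+\langle\!\langle\eta\rangle\!\rangle+\e Y\big).
\end{equation}
Lemma \ref{right} gives
\[
\langle\!\langle r\rangle\!\rangle^2\lesssim Z_0^2+\sigma^{-1}(\e Y^2+Y^6)\lesssim Z_0^2+\sigma^{-1}\e^{1/100}Y^2.
\]
For $y\ge R_*$ we have $|h(y)|^3\le3\|h\|_4^2\|h_y\|_{L^2(R_*,\infty)}\lesssim Z^2r$. Hence
\begin{equation}\label{b3}
\langle\!\langle\eta\rangle\!\rangle\lesssim e^{\kappa R_*}\langle\!\langle r\rangle\!\rangle^{1/3}Y^{2/3}\lesssim e^{\kappa R_*}\big(Z_0^{1/3}Y^{2/3}+\sigma^{-1}\e^{1/600}Y\big).
\end{equation}
Combining \eqref{b1}--\eqref{b3} with $Z_0\le Y$, we obtain
\[
Y\lesssim\sigma^{-4}\e^{-1/10000}\big(Z_0^{1/3}Y^{2/3}+\e^{1/600}Y\big).
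\]
The last term is absorbed by the left side. Thus $Y\le\e^{-1/1000}Z_0\le\e^{1/250}$, as claimed.

By continuity, the decomposition and this bound persist as long as $u$ exists. On a bounded interval of $s$, $\lambda$ is bounded below, so $u$ is bounded in $H^1$. Hence $w$ is defined for all $s\ge0$, and $Z(s)\le e^{-\beta_Vs/10}$.

{\bf Step 2.} \emph{Return to the original variables.} In this step constants may depend on $p$ and $u$. By \eqref{mod1}, $|\beta-\beta_V|+|\gamma-\gamma_V|=O(e^{-\beta_Vs/10})$. So $\lambda e^{\beta_Vs}$ has a positive limit, and $e^{-\beta_Vs/10}=O(\lambda^{1/10})$. Integrating $t_s=\lambda^3$ and $x_s=\gamma\lambda$, we find that $t$ and $x(t)$ have finite limits $T$ and $x^*$, with
\[
T-t=\frac{\lambda^3}{3\beta_V}\big(1+O(\lambda^{1/10})\big),\qquad\frac{x^*-x(t)}\lambda=\frac{\gamma_V}{\beta_V}+O(\lambda^{1/10}).
\]
Since $\|u_x\|_2=\lambda^{\sigma-1}\|w_y\|_2\to\infty$, $T$ is the blow-up time. By \eqref{W3}, the rescaled solution in \eqref{conv} is at distance $O(\lambda^{1/10})=O((T-t)^{1/30})$ in $\X$ from
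\[
z\mapsto(3\beta_V)^{-\alpha/3}\,V\big(\gamma_V/\beta_V+(3\beta_V)^{-1/3}z\big).
\]
By the definitions of $V$, $\beta_V$ and $\gamma_V$, this function is $U_p$.
\end{proof}

\section{Every long collapse reaches the self-similar profile}

We first record a consequence of \eqref{tube}. Let $v=w-Q_p$ and $\ell_0=\|v\|_\loc$. The Gagliardo--Nirenberg inequality gives $\int|v|^{p+1}\lesssim\delta_0^4\|v_y\|_2^2$. Expanding the energy, we get
\begin{equation}\label{Elow}
E(w)\ge E(Q_p)-(v,Q_p)+\tfrac14\|v_y\|_2^2-C\ell_0^2.
\end{equation}

\begin{proposition}\label{trap}
Let $w$ be normalized and satisfy \eqref{tube} on $[s_1,s_2]$. Assume that
\[
\lambda(s_2)\le\exp(-\sigma^{-3/4})\,\lambda(s_1).
\]
Then $\|w(s)-V\|_\X\le\e^{1/200}$ for some $s\in[s_1,s_2]$.
\end{proposition}

\begin{proof}
By scaling we may assume $\lambda(s_1)=1$. Then $|E(w)|\lesssim\lambda^{2-2\sigma}$ by \eqref{cons}.

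{\bf Step 1.} \emph{Choice of a window.} For an integer $1\le j\le\sigma^{-1/2}$, define an interval $J_j$ as follows. It ends at the first time when $\lambda=\e^{(j+1)/4}$, and it begins at the last earlier time when $\lambda=\e^{j/4}$. These intervals exist because $\sigma^{-1/2}R_*\ll\sigma^{-3/4}$, and their interiors are disjoint. By Proposition \ref{int}, one of them, say $J=J_j$, satisfies
\begin{equation}\label{good}
\int_J\ell_0^2\,ds\lesssim\sigma^{1/2}.
\end{equation}
On $J$ we have $\e^{(j+1)/4}\le\lambda\le\e^{j/4}$.

Since $|\beta|\lesssim\ell_0\lesssim\delta_0$, we have $|J|\ge1$. By Lemma \ref{mass}, $\ell_0^2$ is uniformly Lipschitz, so \eqref{good} implies $\ell_0\lesssim\sigma^{1/8}$ on $J$. On the other hand $|E(w)|\lesssim\e^{1/4}$ on $J$, so \eqref{EQ} and \eqref{Elow} give $\ell_0\gtrsim\sigma$ there. Using \eqref{good} again, we conclude that
\begin{equation}\label{Jb}
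|\beta|\le\sigma^{1/10}\ \text{ on }J,\qquad|J|\le\sigma^{-2}.
\end{equation}
Let $J'=[s_3,s_4]$ be the part of $J$ after the last time at which $\lambda=\e^{j/4+1/8}$. Then $\lambda(s_4)=\e^{1/8}\lambda(s_3)$.

{\bf Step 2.} \emph{The radiation on the right.} We use Lemma \ref{right} with $W=Q_p$, so that $h=v$. Since $\phi$ is increasing and $v(y)^4\le4\|v\|_2^2\int_y^\infty v_y^2$, we have $\sup v^4\phi\le4\delta_0^2r^2$. Moreover $\phi'\lesssim\e$ for $y\le0$, and $\phi'\lesssim e^{-y/R_*}\phi$ for $y\ge0$. Consequently
\[
\int|v|^{p+1}\phi\lesssim\delta_0^4r^2,\qquad\int|v|^{p+1}\phi'\lesssim\e+k(s)\,r^2,\qquad k(s):=\int v^2e^{-|y|/R_*}.
\]
For a suitable constant $C_1$, the function $\mathcal R_1=\mathcal R+C_1\e$ therefore satisfies
\[
\tfrac14r^2\le\mathcal R_1\lesssim1,\qquad(\mathcal R_1)_s+2(1-\sigma)\beta\mathcal R_1\lesssim\e+k\mathcal R_1\quad\text{on }J.
\]
By Lemma \ref{mass} with $y_0=0$ and $A=R_*$, and by \eqref{good},
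\[
\int_Jk\,ds\lesssim R_*\big(\delta_0^2+R_*^2\sigma^{1/2}\big)\lesssim\delta_0^2R_*.
\]
As $\delta_0$ is small, $\exp(C\int_Jk)\le\e^{-1/100}$. We apply Gronwall's lemma to $\lambda^{-2+2\sigma}\mathcal R_1$. We use \eqref{Jb}, and the fact that $\lambda$ varies by at most a factor $\e^{-1/4}$ on $J$. The result is
\[
r^2\lesssim\e^{-1/100}\big(\e^{(1-\sigma)/4}+\sigma^{-2}\e^{1/2}\big)\le\e^{1/5}\quad\text{on }J'.
\]
In particular, on $J'$,
\begin{equation}\label{rsmall}
\|v\|_{L^\infty(R_*,\infty)}+\|v_y\|_{L^2(R_*,\infty)}\lesssim\e^{1/20}.
\end{equation}

{\bf Step 3.} \emph{The local error.} From now on $W=V$, $h=w-V$ and $R=R_*$. By \eqref{rsmall} and \eqref{leak}, $\eta\lesssim e^{\kappa R_*}\e^{1/20}$ on $J'$. Also $n(s_3)\lesssim e^{\kappa R_*}$. We apply Lemma \ref{attr} on $J'$. Let $s_3'=s_3+R_*^2$. By \eqref{Jb}, $\lambda$ changes by less than a factor $2$ in a time $R_*^2$. So $s_3'<s_4$, $\lambda(s_3')\sim\lambda(s_3)$, and
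\[
\zeta\le\e^{1/25}\quad\text{on }[s_3',s_4].
\]

We next bound $a$ from below on $[s_3',s_4]$. By \eqref{EQ} and \eqref{Vexp},
\[
E(Q_p)=m\beta_V+O(\delta_0\sigma),\qquad(v,Q_p)=m(\beta_V+a)+O(\delta_0\sigma).
\]
Moreover $\ell_0\lesssim\sigma+\ell\lesssim\sigma+|a|$, and $|E(w)|\lesssim\e^{1/4}$. So \eqref{Elow} gives $ma\ge-C\delta_0\sigma-Ca^2$. As $|a|\lesssim\delta_0$, it follows that $a\ge-C\delta_0\sigma\ge-\beta_V/2$.

Thus \eqref{adec} holds on $[s_3',s_4]$. In particular $\lambda$ is decreasing there, and
\[
\ell(s)\lesssim\frac{\lambda(s)}{\lambda(s_3)}+\sigma^{-1}\e^{1/25}.
\]
For $i=1,2,3$ let $\bar s_i\in[s_3',s_4]$ be the time at which $\lambda=\e^{i/25}\lambda(s_3)$. It exists because $3/25<1/8$. We have shown that
\[
\ell\le\e^{1/30}\quad\text{on }[\bar s_1,s_4].
\]

{\bf Step 4.} \emph{The global error.} Write $V-Q_p=V_1+V_2$, where $V_1=(V-Q_p)\chi(\e|y|-1)$. By \eqref{W1},
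\[
\|V_1\|_2^2\lesssim\sigma R_*,\qquad\|V_2'\|_2^2+\int|V_2|^{p+1}\lesssim\e.
\]
So $h+V_2=v-V_1$ has norm $O(\delta_0)$ in $L^2\cap L^\infty$. The Gagliardo--Nirenberg inequality for this function gives
\[
\int|h|^{p+1}\le\delta_0\|h_y\|_2^2+C\e.
\]
Hence Lemma \ref{glob} applies on $[\bar s_1,s_4]$ with $\rho^2=C\e$. Note that $|\mathcal E|+X\lesssim1$. By \eqref{g1},
\[
\|h_y\|_2^2\lesssim\e^{1/25}+\sigma^{-1}\e^{1/15}\lesssim\e^{1/25}\quad\text{on }[\bar s_2,s_4].
\]
Then \eqref{g2} gives $X(\bar s_3)\lesssim\e^{1/125}+\sigma^{-1}\e^{1/50}$. Therefore $Z(\bar s_3)\le\e^{1/200}$.
\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}

We need a variational lemma which is uniform in $p$.

\begin{lemma}\label{var}
For every $\delta'>0$ there is $\delta>0$ with the following property. Suppose that $\sigma\le\delta$ and that $\bar w\in H^1$ satisfies
\[
\|\bar w_y\|_2=\|Q_p'\|_2,\qquad\|\bar w\|_2\le(1+2\delta)\|Q_p\|_2,\qquad E(\bar w)\le\delta.
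\]
Then a translate of $\bar w$ or of $-\bar w$ is within $\delta'$ of $Q_p$ in $H^1$.
\end{lemma}

\begin{proof}
Consider a sequence $(p_i,\bar w_i)$ satisfying the hypotheses with $\delta=\delta_i\to0$. It is bounded in $H^1$, and $Q_{p_i}\to Q$ in $H^1$. On bounded subsets of $H^1$, the energy converges uniformly to the critical energy $E_5$ as $p\to5$. Thus
\[
\|\bar w_i'\|_2\to\|Q'\|_2,\qquad\limsup\|\bar w_i\|_2\le\|Q\|_2,\qquad\limsup E_5(\bar w_i)\le0.
\]
Such a sequence is optimizing for the sharp Gagliardo--Nirenberg inequality \cite{We}. It is classical that it converges to $Q$ in $H^1$, up to signs and translations; see \cite{Me}.
\end{proof}

We choose $\delta'\ll\delta_0$, so that $\delta'$-closeness to $Q_p$ gives \eqref{tube} after modulation. We let $\delta^*$ be the corresponding $\delta$.

Let $u_0\in\mathcal A_p$ be nonzero. By scaling we may assume $\|u_0'\|_2=\|Q_p'\|_2$. Define
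\[
\bar\lambda(t)=\Big(\frac{\|Q_p'\|_2}{\|u_x(t)\|_2}\Big)^{\frac1{1-\sigma}},\qquad\bar w(t,y)=\bar\lambda^\alpha u(t,\bar\lambda y).
\]
Then $\bar\lambda(0)=1$ and $\|\bar w_y\|_2=\|Q_p'\|_2$. Whenever $\bar\lambda\ge K_p^{-1}$,
\begin{equation}\label{mb}
\|\bar w\|_2=\bar\lambda^{-\sigma}\|u_0\|_2\le e^{2\sigma^{1/4}}(1+\delta^*)^{\frac1{1-\sigma}}\|Q_p\|_2\le(1+2\delta^*)\|Q_p\|_2.
\end{equation}

\subsection{Proof of Theorem \ref{T1}}
If $\bar\lambda\ge K_p^{-1}$ on $[0,T)$, then (Bounded) holds.

Otherwise, let $t_2$ be the first time at which $\bar\lambda=K_p^{-1}$, and let $t_1$ be the last earlier time at which $\bar\lambda=\sigma$. On $[t_1,t_2]$ we have \eqref{mb} and $E(\bar w)=\bar\lambda^{2-2\sigma}E(u_0)\le C\sigma$. So Lemma \ref{var} applies. The sign in that lemma is constant by continuity, and after replacing $u$ by $-u$ if necessary it is positive. Hence $u$ has a normalized decomposition satisfying \eqref{tube} on $[t_1,t_2]$. Since $\|w_y\|_2\sim1$, we have $\lambda\sim\bar\lambda$, and
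\[
\frac{\lambda(t_2)}{\lambda(t_1)}\le\frac C{\sigma K_p}\le\exp(-\sigma^{-3/4}).
\]
Propositions \ref{trap} and \ref{stab} now give (Blow-up).

In particular, for $u_0\in\mathcal A_p$, (Blow-up) holds if and only if $\|u_x(t)\|_2>K_p\|u_0'\|_2$ for some $t\in[0,T)$. This condition is open, by continuous dependence on the data.\qed

\subsection{Proof of Theorem \ref{T2}}
The sharp Gagliardo--Nirenberg inequality \cite{We} can be written as
\[
\mathcal M(u)\ge\Upsilon\big(\mu(u)^{2/\sigma}\big),\qquad\Upsilon(x)=\tfrac12x-C_px^{(p-1)/4}.
\]
Equality holds exactly for multiples of rescaled translates of $Q_p$. The function $\Upsilon$ increases from $0$ to its maximum $\mathcal M(Q_p)$, which it attains at $\mu(Q_p)^{2/\sigma}$, and then decreases. It follows that nonzero data with $E(u_0)\le0$, as well as the data $aQ_p$ with $a>1$, satisfy $\mu(u_0)>\mu(Q_p)$ and $\mathcal M(u_0)<\mathcal M(Q_p)$. This proves the last assertion of the theorem.

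Now assume $\mu(u_0)>\mu(Q_p)$ and $\mathcal M(u_0)\le\mathcal M(Q_p)$. If $\mu(u(t))=\mu(Q_p)$ at some time, then equality holds above. In that case $u$ is a soliton up to the symmetries, which contradicts $\mu(u_0)>\mu(Q_p)$. So $\mu(u(t))>\mu(Q_p)$ for all $t$. This means $M(\bar w)>M(Q_p)$, and hence $E(\bar w)\le E(Q_p)\lesssim\sigma$.

Suppose that (Blow-up) does not occur in positive time. By the previous subsection, $\bar\lambda\ge K_p^{-1}$ for all $t\ge0$. By \eqref{mb} and Lemma \ref{var}, up to a sign, \eqref{tube} holds for all $t\ge0$. By \eqref{cons}, $\lambda$ is bounded, so $s\to\infty$ as $t\to\infty$. Proposition \ref{int} gives $\int_0^\infty\ell_0^2\,ds<\infty$. Since $\ell_0^2$ is Lipschitz, $\ell_0(s)\to0$. From \eqref{Elow}, as $s\to\infty$,
\[
E(w)\ge E(Q_p)+\tfrac14\|v_y\|_2^2+o(1),\qquad M(w)=M(Q_p)+\|v\|_2^2+o(1).
\]
But $\mathcal M(w)=\mathcal M(u_0)\le\mathcal M(Q_p)$ and $E(Q_p)>0$. Therefore $\mathcal M(u_0)=\mathcal M(Q_p)$ and $\|v(s)\|_{H^1}\to0$. The same argument applies in negative time. This proves (1), and the second sentence of (2).

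Finally, suppose that (Blow-up) occurs in neither direction. Then \eqref{tube} holds for all $s\in\R$, and $\|v(s)\|_2\to0$ as $s\to\pm\infty$. Proposition \ref{int} gives $\int_\R\ell_0^2\,ds=0$. So $v\equiv0$, which contradicts $\mu(u_0)>\mu(Q_p)$.\qed

\end{document}
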